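\documentclass{amsart}
\usepackage[margin=95pt]{geometry}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title{Primitive divisors in number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be a nonzero algebraic number of degree $d$, not a root of unity. Schinzel proved that $\gamma^n-1$ has a primitive divisor once $n$ exceeds a bound depending only on $d$. The known bounds, going back to Stewart in 1977, are exponential in $d$. We show that
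\[
n \; \ge \; \max\{n_0,\; d^3(\log 2d)^6\}
\]
suffices, where $n_0$ is an effective absolute constant. We also extend Stewart's solution of Erd\H{o}s's problem on the greatest prime factor of $2^n-1$ to algebraic numbers of every degree, and give an estimate for $p$-adic linear forms in logarithms that is polynomial in the degree. The proofs combine the action of Frobenius on roots of unity with Baker's method.
\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma$ be a nonzero element of a number field $K$, not a root of unity. A prime ideal $\fp$ of $K$ is a \emph{primitive divisor} of $\gamma^n-1$ if $\gamma$ is a unit at $\fp$ and has multiplicative order exactly $n$ modulo $\fp$. Whether such a prime exists does not depend on the choice of $K$. For rational $\gamma$ there is one for every $n>6$, by the theorem of Zsigmondy \cite{Zs}. For the quadratic numbers attached to Lucas sequences there is one for every $n>30$, by the theorem of Bilu, Hanrot and Voutier \cite{BHV}.

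In 1974, Schinzel \cite{Sch} proved that $\gamma^n-1$ has a primitive divisor as soon as $n$ exceeds a bound depending only on the degree $d$ of $\gamma$. For quotients of coprime algebraic integers, Stewart \cite{St77} obtained the explicit condition
\[
n>\max\{2(2^d-1),\; e^{452}d^{67}\}.
\]
Bilu and Luca \cite[Theorem 4.2]{BL} showed that, for arbitrary $\gamma$, it is enough to have
\[
n\ge \max\{2^{d+1},\; 10^{30}d^{9}\}.
\]
The exponential term in these results comes from primes that divide the cyclotomic value $\Phi_n(\gamma)$ without being primitive. Such a prime may have a residue field with $2^d$ elements, and its multiplicity has been controlled only for $n$ beyond that size. Our main result removes the exponential term.

\begin{thm}\label{thm1}
There is an effectively computable absolute constant $n_0$ with the following property. Let $\gamma$ be a nonzero algebraic number of degree $d$, not a root of unity. If
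\[
n\; \ge\; \max\{n_0,\; d^3(\log 2d)^6\},
\]
then $\gamma^n-1$ has a primitive divisor. Moreover, it has one lying above a rational prime greater than $\sqrt{n/d}$.
\end{thm}

The example $\gamma=2^{1/d}$, $n=d$ shows that the bound must grow at least linearly in $d$. Thus its true order of growth is polynomial. The related problem in which the excluded primes form a fixed finite set has been studied by Baker, Ih and Rumely \cite{BIR}, and for $\gamma$ of bounded degree by Yap \cite{Yap}.

When the field is fixed, one can ask for a much larger prime. Erd\H{o}s conjectured that the greatest prime factor of $2^n-1$, divided by $n$, tends to infinity. Stewart \cite{St13} proved this, using an estimate of Yu \cite{Yu}, with a lower bound of the shape
\begin{equation}\label{eq:shape}
n\exp\left(\kappa\,\frac{\log n}{\log\log n}\right),\qquad \kappa>0.
\end{equation}
His theorem covers rational $\gamma$ and quadratic $\gamma$ of norm $\pm1$, and was made uniform by Bilu, Gun and Hong \cite{BGH}. Bilu, Hong and Luca \cite{BHL} treated the orders of elliptic curves over finite fields, and Hong \cite{Hong} treated all quadratic $\gamma$. For rational $\gamma$ and for Lucas sequences, Jaswal \cite{Jas} has recently reached $n^{3/2-\varepsilon}$ for almost all $n$.

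As far as we know, the analogue of Erd\H{o}s's conjecture has remained open in degree $d \ge 3$. The difficulty again lies with the residue fields. A primitive divisor of residue degree $f_\fp$ satisfies only $p^{f_\fp}\equiv1\pmod n$, and the known bounds for its multiplicity involve $p^{f_\fp}$ rather than $p$. We settle the problem in every degree.

\begin{thm}\label{thm2}
Let $K$ be a number field. There are effectively computable positive constants $\kappa$ and $n_1$, depending only on $K$, with the following property. If $\gamma\in K^\times$ is not a root of unity and $n\ge n_1$, then $\gamma^n-1$ has a primitive divisor lying above a rational prime greater than \eqref{eq:shape}.
\end{thm}

This applies to the Lehmer--Pierce numbers \cite{Leh} of any polynomial.

\begin{cor}\label{cor}
Suppose that $F\in\Z[X]$ is nonzero and has a root that is neither zero nor a root of unity. There is a constant $\kappa>0$ such that, for all large $n$, the resultant $\Res(F,X^n-1)$ is divisible by a prime greater than \eqref{eq:shape}. The same holds for $\#A(\F_{q^n})$, where $A/\F_q$ is any abelian variety of positive dimension.
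\end{cor}

The general estimates for $p$-adic linear forms in logarithms, such as those of Yu \cite{Yu}, contain a factor that can be as large as $p^{f_\fp}$. Unlike their Archimedean counterparts, they are therefore exponential in the degree, even for $p=2$. Our argument removes this factor too. We write $h$ for the absolute logarithmic Weil height.

\begin{thm}\label{thm3}
Let $K$ be a number field of degree $d$, and let $\fp$ be a prime ideal of $K$ above $p$. Let $\alpha_1,\dots,\alpha_r\in K$ be multiplicatively independent units at $\fp$, and put $h_i=\max\{1,h(\alpha_i)\}$. Let $b_1,\dots,b_r$ be integers, not all zero, of absolute value at most $B$, where $B \ge 3$. Then
\[
\ord_\fp\bigl(\alpha_1^{b_1}\cdots\alpha_r^{b_r}-1\bigr)\;\le\;(c\,r\,p^2d^4)^r\,d^9\,h_1\cdots h_r\,(\log B)^2,
\]
where $c$ is an effectively computable absolute constant.
\end{thm}

The gain here is in the dependence on $d$. In $B$, the bound is weaker than Yu's by a factor $\log B$.

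All three theorems rest on one observation. If $\gamma$ is $p$-adically close to a root of unity of order prime to $p$, then $\gamma^p$ is equally close to a conjugate of $\gamma$. The order of the root of unity and the size of the residue field play no part in this. Comparing $\gamma^p$ with the conjugates of $\gamma$ is an idea of Dobrowolski \cite{Dob}, and Frobenius was used to keep algebraic numbers $p$-adically away from roots of unity by Tate and Voloch \cite{TV}. In degree two, inert primes are handled by means of the conjugate of $\gamma$ in \cite{BHL} and \cite{Hong}. For Theorem~\ref{thm2} we also need Stewart's device \cite{St13} of adjoining many auxiliary numbers of small height to a linear form.

The plan of the paper is this. Section~\ref{sec:res} introduces the resultants $R_n$ and bounds them from below. Section~\ref{sec:frob} bounds the power of a prime dividing $R_n$, and Theorem~\ref{thm1} follows in Section~\ref{sec:pf1}. In Section~\ref{sec:lfl} we prove the estimate for linear forms in logarithms that the other two theorems require. We deduce Theorem~\ref{thm3} in Section~\ref{sec:pf3}, and Theorem~\ref{thm2} and its corollary in Section~\ref{sec:pf2}.

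\section{Cyclotomic resultants}\label{sec:res}

Implied constants are effective throughout, and they are absolute except in Section~\ref{sec:pf2}. We write $v$ for the valuation on $\Qpbar$ with $v(p)=1$, and $\omega(n)$ for the number of distinct prime factors of $n$. We use the standard bounds $\varphi(n)\gg n/\log\log n$ and $C^{\omega(n)}\ll_{C,\varepsilon}n^\varepsilon$.

Let $\gamma$ be as in Theorem~\ref{thm1}, and let
\[
f(X)=a(X-\gamma_1)\cdots(X-\gamma_d),\qquad a>0,
\]
be its minimal polynomial over $\Z$. The roots are taken in $\mathbb{C}$ or in $\Qpbar$, according to context. The Mahler measure $M=a\prod_i\max\{1,|\gamma_i|\}$ satisfies $\log M=d\,h(\gamma)$, and Dobrowolski's theorem \cite{Dob} gives
\begin{equation}\label{eq:dob}
\log M\gg(\log 2d)^{-3}.
\end{equation}
For $n\ge3$ we define the positive integer
\[
R_n=|\Res(f,\Phi_n)|=a^{\varphi(n)}\prod_{i=1}^d|\Phi_n(\gamma_i)|.
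\]

\begin{lem}\label{lem:local}
For every prime $p$,
\begin{equation}\label{eq:local}
v(R_n)=\sum_{v(\gamma_i)=0}v(\Phi_n(\gamma_i)).
\end{equation}
If $p\mid R_n$ and $p\nmid n$, then $\gamma^n-1$ has a primitive divisor above $p$.
\end{lem}

\begin{proof}
Gauss's lemma gives
\begin{equation}\label{eq:gauss}
v(a)=-\sum_i\min\{0,v(\gamma_i)\}.
\end{equation}
If $v(\gamma_i)<0$, then $v(\Phi_n(\gamma_i))=\varphi(n)v(\gamma_i)$. If $v(\gamma_i)>0$, then $\Phi_n(\gamma_i)$ is a unit. This proves \eqref{eq:local}.

Suppose that $p\mid R_n$ and $p\nmid n$. Then some unit $\gamma_i$ is congruent to a root of unity of order $n$, and so its reduction has order $n$. The embedding $\gamma\mapsto\gamma_i$ determines the required prime ideal.
\end{proof}

We shall need the following special case of \cite[Corollary 2.3]{Mat}.

\begin{thm}[Matveev]\label{thm:mat}
Let $\alpha_1,\alpha_2$ be nonzero elements of a subfield of $\mathbb{C}$ of degree $d$, with fixed nonzero logarithms, and let $A_j\ge\max\{d\,h(\alpha_j),|\log\alpha_j|,1\}$. Let $b_1,b_2$ be integers of absolute value at most $B$, where $B \ge 1$. If $\Lambda=b_1\log\alpha_1+b_2\log\alpha_2$ is nonzero, then
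\[
-\log|\Lambda|\le 2^{32}\,d^2A_1A_2\log(ed)\log(eB).
\]
\end{thm}

For the rest of this section, suppose that $n\ge3$ and
\begin{equation}\label{eq:range}
n\ge d^3(\log2d)^6.
\end{equation}
Then $d\le n^{1/3}$. Considering the cases $d\le n^{1/4}$ and $d>n^{1/4}$ separately, we find that
\begin{equation}\label{eq:error}
d^3(\log2d)^4\log n\ll \frac{n}{\log n}.
\end{equation}

\begin{lem}\label{lem:size}
Under \eqref{eq:range}, we have $\log R_n\ge\bigl(\varphi(n)-O(n/\log n)\bigr)\log M$.
\end{lem}

\begin{proof}
Since $\Phi_n$ is reciprocal,
\[
\log R_n=\varphi(n)\log M+\sum_i\log|\Phi_n(z_i)|,
\]
where $z_i\in\{\gamma_i,\gamma_i^{-1}\}$ is chosen with $|z_i|\le1$. Fix $z=z_i=\rho e^{i\vartheta}$, and let $\mu_k$ denote the group of $k$-th roots of unity. For $k\ge1$ we have $1-\rho\le1-\rho^k\le|z^k-1|$, and hence $|e^{ik\vartheta}-1|\le2|z^k-1|$. It follows that
\[
\dist(z,\mu_k)/(1+\pi)\;\le\;|z^k-1|\;\le\;\min\{2,\;k\dist(z,\mu_k)\}.
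\]
Let $\zeta$ be an element of $\mu_n$ nearest to $z$. Every other element of $\mu_n$ is at distance at least $2/n$ from $z$. For $k\mid n$, the quantity $\log|z^k-1|$ is therefore $\log|z-\zeta|+O(\log n)$ if $\zeta\in\mu_k$, and $O(\log n)$ otherwise.

We insert this in the formula $\Phi_n(z)=\prod_{k\mid n}(z^k-1)^{\mu(n/k)}$. The total coefficient of $\log|z-\zeta|$ is $1$ if $\zeta$ has order $n$, and $0$ otherwise. Thus
\[
\log|\Phi_n(z)|\ge\min\{0,\log|z^n-1|\}-O(2^{\omega(n)}\log n).
\]
If $|z^n-1|\le1/2$, there is an integer $b$ with $|b|\le n+1$ and
\[
0<|n\log z-b\log(-1)|\le2|z^n-1|,
\]
the logarithms being principal. Theorem~\ref{thm:mat} then gives
\[
-\log|z^n-1|\ll d^2(\log2d)(1+\log M)\log n.
\]
Summing over $i$ and using \eqref{eq:dob}, we see that $\log R_n$ falls short of $\varphi(n)\log M$ by at most
\[
O\Bigl(\bigl(d^3(\log2d)^4+d(\log2d)^3\,2^{\omega(n)}\bigr)\log n\,\log M\Bigr).
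\]
The lemma follows from \eqref{eq:error} and $d\le n^{1/3}$.
\end{proof}

\section{Frobenius and small primes}\label{sec:frob}

Fix an element $\sigma\in\Gal(\Qpbar/\Q_p)$ that induces $x\mapsto x^p$ on the residue field. It preserves $v$ and permutes the $\gamma_i$. Moreover $\sigma\zeta=\zeta^p$ for every root of unity $\zeta$ of order prime to $p$.

\begin{lem}\label{lem:frob}
Write $n=mQ$, where $Q\ge1$ is a power of $p$ and $p\nmid m$. Then
\[
v(R_n)\log p\;\le\; d^2\log2+(p+1)\,Q\,d\log M.
\]
\end{lem}

\begin{proof}
Consider the rational number
\[
N=a^{(p+1)Qd}\prod_{i,j}\bigl(\gamma_i^{pQ}-\gamma_j^{Q}\bigr).
\]
It is nonzero, because $\gamma_i^{pQ}$ has height $pQ\,h(\gamma)$, while $\gamma_j^Q$ has height $Q\,h(\gamma)$, and $h(\gamma)>0$. Estimating each factor trivially gives $|N|\le2^{d^2}M^{(p+1)Qd}$. By \eqref{eq:gauss},
\begin{equation}\label{eq:vN}
v(N)=\sum_{i,j}\Bigl(v(\gamma_i^{pQ}-\gamma_j^Q)-pQ\min\{0,v(\gamma_i)\}-Q\min\{0,v(\gamma_j)\}\Bigr),
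\end{equation}
and every summand is nonnegative. The same is true at all other primes, so $N$ is an integer. It is now enough to show that $v(R_n)\le v(N)$.

Let $\gamma_i$ be a unit with $v(\Phi_n(\gamma_i))>0$. The polynomial $\Phi_n(X)$ divides $\Phi_m(X^Q)$, and the $m$-th roots of unity are pairwise incongruent. Hence there is an $m$-th root of unity $\zeta$ with
\[
v(\Phi_n(\gamma_i))\le v(\Phi_m(\gamma_i^Q))=v(\gamma_i^Q-\zeta).
\]
Put $\gamma_j=\sigma\gamma_i$. Both $\gamma_i^{pQ}-\zeta^p$ and $\gamma_j^Q-\zeta^p=\sigma(\gamma_i^Q-\zeta)$ have valuation at least $v(\gamma_i^Q-\zeta)$. The summand $(i,j)$ in \eqref{eq:vN} is therefore at least $v(\Phi_n(\gamma_i))$. We sum over $i$ and apply \eqref{eq:local}.
\end{proof}

The next lemma, for large $Q$, is the usual ramification argument.

\begin{lem}\label{lem:ram}
In the same notation, if $\varphi(Q)>d$ then $v(R_n)\le d$.
\end{lem}

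\begin{proof}
Let $x=\gamma_i$ be a unit with $v(\Phi_n(x))>0$. Write $x=\zeta y$, where $\zeta\in\Q_p(x)$ is the Teichm\"uller representative of $x$. The ramification index of $\Q_p(x)$ is at most $d$, so $v(y-1)\ge1/d>1/\varphi(Q)$. The roots of $\Phi_n$ congruent to $x$ are the $\varphi(Q)$ numbers $\zeta\xi$, where $\xi$ has order $Q$. For each of them,
\[
v(x-\zeta\xi)=v(y-\xi)=v(1-\xi)=1/\varphi(Q).
\]
Thus $v(\Phi_n(x))=1$, and \eqref{eq:local} finishes the proof.
\end{proof}

\begin{lem}\label{lem:prim}
Under \eqref{eq:range},
\[
\sum_{p\nmid n}\ord_p(R_n)\log p\;\ge\;\bigl(\varphi(n)-O(n/\log n)\bigr)\log M.
\]
\end{lem}

\begin{proof}
Let $p\mid n$, and let $Q$ be as above. If $\varphi(Q)\le d$, then $p\le d+1$ and $Q\le2d$, so that $(p+1)Q\le6d^2$. Lemmas~\ref{lem:frob} and~\ref{lem:ram} therefore give
\[
\sum_{p\mid n}\ord_p(R_n)\log p\le d\log n+\omega(n)\bigl(d^2+6d^3\log M\bigr).
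\]
By \eqref{eq:dob} and \eqref{eq:error}, this is $O(n\log M/\log n)$. Now apply Lemma~\ref{lem:size}.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec:pf1}

Assume \eqref{eq:range} and put $P=\sqrt{n/d}$, so that $P\ge n^{1/3}$. There are $O(P/\log n)$ primes up to $P$. By Lemma~\ref{lem:frob} with $Q=1$,
\[
\sum_{p\le P,\; p\nmid n}\ord_p(R_n)\log p\;\ll\;\frac{Pd^2+P^2d\log M}{\log n}.
\]
Here $P^2d=n$. Also, by \eqref{eq:dob} and \eqref{eq:range},
\[
Pd^2\ll n^{1/2}d^{3/2}(\log2d)^3\log M\le n\log M.
\]
Combining these estimates with Lemma~\ref{lem:prim}, we obtain
\[
\sum_{p>P,\; p\nmid n}\ord_p(R_n)\log p\;\ge\;\bigl(\varphi(n)-O(n/\log n)\bigr)\log M.
\]
Since $\varphi(n)\gg n/\log\log n$, the right-hand side is positive once $n$ exceeds an effective absolute constant. Then $R_n$ has a prime factor $p>P$ with $p\nmid n$, and Lemma~\ref{lem:local} supplies a primitive divisor above it. \qed

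\section{An estimate for linear forms in $p$-adic logarithms}\label{sec:lfl}

The following proposition is a variant of the main estimate of Yu \cite{Yu}. We need a version that depends on the residue field only through the subgroup generated by the given numbers, and that assumes nothing about their square or cube roots. We include a proof. It follows the Kummer descent of Baker and Stark \cite{BS}, with the pigeonhole argument used by Matveev and Yu.

Put $\theta=1$ if $p$ is odd, and $\theta=2$ if $p=2$.

\begin{prop}\label{prop:lfl}
Let $K\subset\Qpbar$ be a number field of degree at most $D$. Let $\alpha_1,\dots,\alpha_r\in K$ be multiplicatively independent, with
\[
\alpha_i=\xi_i\exp(\ell_i),\qquad v(\ell_i)\ge\theta,
\]
where the $\xi_i$ are roots of unity generating a group of order $g$. Let $h_i\ge\max\{1,h(\alpha_i)\}$, and put $\Omega=h_1\cdots h_r$. Let $b_1,\dots,b_r$ be integers, not all zero, of absolute value at most $B$, where $B\ge3$. Then
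\[
v(b_1\ell_1+\dots+b_r\ell_r)\;\le\; c_0^r\,D^4(\log p)(\log B)^2\max\left\{1,\;g\,\Omega\left(\frac{rD}{\log p}\right)^{r}\right\},
\]
where $c_0$ is an effective absolute constant.
\end{prop}

We use two standard tools. The first is a consequence of the product formula. Let $u=(u_\lambda)$ be a finite family of $p$-adic units in a number field of degree at most $D'$, with projective height $h(u)$, and let the $m_\lambda$ be integers. If $\sum m_\lambda u_\lambda\ne0$, then
\begin{equation}\label{eq:liou}
v\Bigl(\sum m_\lambda u_\lambda\Bigr)\log p\le D'\Bigl(h(u)+\log\sum|m_\lambda|\Bigr).
\end{equation}
The second is Siegel's lemma \cite[Theorem 2.9.19]{BG}. Consider $N'$ homogeneous linear equations over $K$ in $N\ge2DN'$ unknowns, each of projective height at most $H$. They have a nonzero solution in rational integers of absolute value at most $Ne^H$.

\begin{proof}[Proof of Proposition~\ref{prop:lfl}]
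Let $q=2$ if $p$ is odd, and $q=3$ if $p=2$. After doubling $D$, we may assume that $K$ contains the $q$-th roots of unity. Dividing the $b_i$ by their greatest common divisor changes the left-hand side by at most $\log B/\log2$. We may thus assume, after renumbering, that $p\nmid b_r$. Write $V=v(\sum b_i\ell_i)$ and put
\[
S=\lceil800\,rD\log B\rceil,\qquad L=S(\log p)\max\left\{1,\;g\,\Omega\left(\frac{600\,rD}{\log p}\right)^r\right\},
\]
\[
T=\left\lfloor\frac{96\,rDL}{\log p}\right\rfloor,\qquad t_j=\left\lfloor\frac{16\,DL}{q^j\log p}\right\rfloor+1\quad(j\ge0).
\]
By \eqref{eq:dob}, there is an absolute constant $c_1\ge1$ such that every element of $K^\times$ other than a root of unity has height at least $1/(c_1D^2)$. Let $J$ be the least integer with $q^J>c_1D^2L$. We shall derive a contradiction from the assumption
\begin{equation}\label{eq:assume}
V\ge4^{r+1}Sq^jt_j\qquad\text{for all }0\le j<J.
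\end{equation}
Since $q^jt_j\ll D^2L$ for $j<J$, this will show that $V\ll4^rD^2SL$, which gives the proposition.

\medskip
\noindent\textbf{Notation.}
For $\lambda\in\Z^r$, write $\alpha^\lambda=\prod\alpha_i^{\lambda_i}$ and $\xi^\lambda=\prod\xi_i^{\lambda_i}$, and put
\[
\ell(\lambda)=\sum_i\lambda_i\ell_i,\qquad E_j(\lambda)=\exp\bigl(\ell(\lambda)/q^j\bigr).
\]
Let $\Lambda_0=\{\lambda:\xi^\lambda=1\}$, a subgroup of index $g$ in $\Z^r$, and let $\Lambda_j=\{\lambda\in\Lambda_0:E_j(\lambda)\in K\}$. These groups decrease with $j$, and $E_j(\lambda)^{q^j}=\alpha^\lambda$ for $\lambda\in\Lambda_0$.

The box $0\le\lambda_i\le L/(rh_i)$ contains a set $A$ of integer points, all in one coset of $\Lambda_0$, with
\[
L^r/(g\,r^r\Omega)\le|A|\le e^L.
\]
The projective point $(\alpha^\lambda)_{\lambda\in A}$ has height at most $L$. Hence, for $\lambda'\in A$ and integers $s\ge1$,
\begin{equation}\label{eq:ht}
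h\bigl((E_j(\lambda-\lambda')^s)_{\lambda\in A}\bigr)\le sL/q^j.
\end{equation}

For $i<r$, put $y_i=b_r\lambda_i-b_i\lambda_r$. For $\tau\in\Z_{\ge0}^{r-1}$, put $|\tau|=\sum\tau_i$ and
\[
\Delta_\tau(\lambda)=\prod_{i<r}\binom{y_i}{\tau_i}\in\Z.
\]
On $A$ we have $Y:=\sum|y_i|\le2BL$, and also $2L/T\le\log p$. So, for $|\tau|\le T$,
\begin{equation}\label{eq:delta}
|\Delta_\tau(\lambda)|\le\binom{Y+T}{T}\le(eBp)^T\le e^{U},\qquad U:=384\,rDL\log B.
\end{equation}

\medskip
\noindent\textbf{The auxiliary function.}
Since $T\ge r$, the number of $\tau$ with $|\tau|\le T$ is
\[
\binom{T+r-1}{r-1}\le\frac{(2T)^{r-1}}{(r-1)!}\le e^r\left(\frac{192\,DL}{\log p}\right)^{r-1}\le\frac{|A|}{2DS},
\]
by the choice of $L$. Siegel's lemma gives integers $c_\lambda$ $(\lambda\in A)$, not all zero, of absolute value at most $e^{L+U+SL}$, such that
\[
\sum_{\lambda\in A}c_\lambda\Delta_\tau(\lambda)\,\alpha^{s\lambda}=0\qquad(1\le s\le S,\ |\tau|\le T).
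\]
As $2L+2U\le SL$, we have
\begin{equation}\label{eq:coeff}
\sum_{\lambda\in A}|c_\lambda\Delta_\tau(\lambda)|\le e^{2SL}\qquad(|\tau|\le T).
\end{equation}

Put $T_0=T$ and $T_{j+1}=T_j-(2r+1)(t_j-1)$. The total decrease is an integer not exceeding $32(2r+1)DL/\log p\le96\,rDL/\log p$. So every $T_j$ is nonnegative. We prove the following assertion by induction, for $0\le j\le J$.

\medskip
\noindent$(\mathcal H_j)$ \emph{There is a nonempty set $A_j\subseteq A$, lying in one coset of $\Lambda_j$, on which $c_\lambda\ne0$, such that the functions
\[
F_\tau(z)=\sum_{\lambda\in A_j}c_\lambda\Delta_\tau(\lambda)\exp\bigl(z\ell(\lambda)/q^j\bigr),\qquad|\tau|\le T_j,
\]
vanish at all integers $s$ with $1\le s\le q^jS$ and $q\nmid s$.}

\medskip
For $j=0$ we take the support of $(c_\lambda)$, noting that $\xi^\lambda$ is constant on $A$. Now assume $(\mathcal H_j)$ for some $j<J$. Write $t=t_j$ and fix $\lambda'\in A_j$.

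\medskip
\noindent\textbf{Interpolation.}
Let $\Sigma\subseteq\{1,\dots,N\}$, where $N\le4^rq^jS$. Suppose that $F_\tau$ vanishes on $\Sigma$ whenever $|\tau|\le T'$. We claim that
\begin{equation}\label{eq:claim}
v(F_\tau(z))\ge|\Sigma|\,t/2\qquad\text{for }z\in\Z_p\text{ and }|\tau|\le T'-(t-1).
\end{equation}

Put $\ell'(\lambda)=\sum_{i<r}\ell_iy_i/b_r$, so that
\[
\ell(\lambda)-\ell'(\lambda)=\frac{\lambda_r}{b_r}\sum_ib_i\ell_i.
\]
Define $G_\tau$ in the same way as $F_\tau$, with $\ell'$ in place of $\ell$. Then $v(F_\tau(z)-G_\tau(z))\ge V$ on $\Z_p$. The identity
\[
y\binom yk=k\binom yk+(k+1)\binom y{k+1}
\]
shows that the derivative $G_\tau^{(k)}$ is a combination, with $p$-adically integral coefficients, of the $G_{\tau'}$ with $|\tau'|\le|\tau|+k$. So, for $\tau$ as in \eqref{eq:claim}, the function $G=G_\tau$ satisfies
\[
v(G^{(k)}(s))\ge V\qquad(s\in\Sigma,\ 0\le k<t).
\]

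The coefficient of $z^k$ in $G$ has valuation at least $k\theta-v(k!)\ge k/2$. Divide $G$, term by term, by the monic polynomial $W(z)=\prod_{s\in\Sigma}(z-s)^t$. This gives $G=WH+R$, where $R$ is a polynomial of degree less than $|\Sigma|t$, and $H$ is a power series whose coefficients tend to zero and have valuation at least $|\Sigma|t/2$. By partial fractions,
\[
R(z)=\sum_{s\in\Sigma}\sum_{k<t}a_{s,k}\,W(z)(z-s)^{k-t},
\]
where $a_{s,k}$ is the $k$-th Taylor coefficient at $s$ of $G(z)\prod_{s'\ne s}(z-s')^{-t}$.

The product $\prod_{s'\ne s}(s-s')$ divides $(s-1)!\,(N-s)!$. Hence it, and each of its factors, has valuation at most $N$. Also $v(k!)\le t$ for $k<t$. Therefore $v(a_{s,k})\ge V-t-2tN$, and this is at least $tN$ by \eqref{eq:assume}. Thus $WH$, $R$ and $F_\tau-G$ all have valuation at least $|\Sigma|t/2$ on $\Z_p$, which proves \eqref{eq:claim}.

\medskip
\noindent\textbf{Extrapolation.}
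We show successively, for $k=1,\dots,2r$, that
\[
F_\tau(s)=0\qquad\text{for }1\le s\le2^kq^jS\text{ and }|\tau|\le T_j-k(t-1).
\]
The previous stage, or $(\mathcal H_j)$ if $k=1$, provides a set $\Sigma$ of at least $2^{k-2}q^jS$ zeros. Since $q^jt\log p>16DL$, we deduce from \eqref{eq:claim} that
\[
v(F_\tau(s))\log p>2^{k+1}DSL.
\]
The number $E_j(\lambda')^{-s}F_\tau(s)$ lies in $K$. If it were nonzero, then \eqref{eq:liou}, \eqref{eq:ht} and \eqref{eq:coeff} would bound the left-hand side by $D(2^kSL+2SL)$, a contradiction.

We apply \eqref{eq:claim} once more, with $\Sigma=\{1,\dots,4^rq^jS\}$. For $|\tau|\le T_{j+1}$ and $1\le s\le q^{j+1}S$, it gives
\[
v(F_\tau(s/q))\log p>8\cdot4^rDSL.
\]
The number
\begin{equation}\label{eq:frac}
E_{j+1}(\lambda')^{-s}F_\tau(s/q)=\sum_{\lambda\in A_j}c_\lambda\Delta_\tau(\lambda)\,E_{j+1}(\lambda-\lambda')^s
\end{equation}
lies in the field $K'=K(E_{j+1}(\mu):\mu\in\Lambda_j)$, which is a Kummer extension of $K$ of degree at most $q^r$. If it were nonzero, then \eqref{eq:liou} would give the upper bound $3q^rDSL$. Hence it vanishes.

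\medskip
\noindent\textbf{Descent.}
For $\mu\in\Lambda_j$, the group $\Gal(K'/K)$ acts on $E_{j+1}(\mu)$ through a character of order dividing $q$. This character is trivial exactly when $\mu\in\Lambda_{j+1}$. So if $q\nmid s$, terms of \eqref{eq:frac} from different cosets of $\Lambda_{j+1}$ lie in different eigenspaces. The sum over each coset must then vanish separately. Taking $A_{j+1}=A_j\cap(\lambda'+\Lambda_{j+1})$, we obtain $(\mathcal H_{j+1})$.

Finally, consider $(\mathcal H_J)$. If $\lambda,\lambda'\in A_J$, then $E_J(\lambda-\lambda')$ lies in $K$ and has height at most $L/q^J<1/(c_1D^2)$. It is thus a root of unity, and $\lambda=\lambda'$ by multiplicative independence. So $A_J$ consists of a single point, and $F_0(1)=c_\lambda E_J(\lambda)\ne0$. This contradicts $(\mathcal H_J)$.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec:pf3}

Embed $K$ in $\Qpbar$ by means of $\fp$, and let $\sigma$ be as in Section~\ref{sec:frob}. The compositum of $K$ and $\sigma K$ has degree at most $d^2$, so
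\[
v\bigl(\alpha_i^p/\sigma\alpha_i-1\bigr)\ge1/d^2.
\]
For a unit $u$ we have $v(u^p-1)\ge\min\{p\,v(u-1),\,v(u-1)+1\}$. Hence there is a power $Q\le2pd^2$ of $p$ such that the numbers
\[
\beta_i=\bigl(\alpha_i^p/\sigma\alpha_i\bigr)^Q
\]
all satisfy $v(\beta_i-1)\ge\theta$. They also satisfy $h(\beta_i)\le4p^2d^2h_i$.

The $\beta_i$ are multiplicatively independent. Indeed, if $\beta^\lambda=1$, then $(\alpha^\lambda)^p$ and $\sigma(\alpha^\lambda)$ have the same height. This forces $h(\alpha^\lambda)=0$, and so $\lambda=0$.

Put $u=\alpha^b$. Then $\beta^b=(u^p/\sigma u)^Q$ and $v(\sigma u-1)=v(u-1)$. Consequently
\[
\ord_\fp(u-1)\le d\,v(u-1)\le d\,v(\beta^b-1)=d\,v\Bigl(\sum b_i\log\beta_i\Bigr).
\]
We apply Proposition~\ref{prop:lfl} to the $\beta_i$, with $g=1$, $D=d^2$ and $\Omega=(4p^2d^2)^rh_1\cdots h_r$. This gives the stated bound. \qed

\section{Proof of Theorem~\ref{thm2}}\label{sec:pf2}

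Let $\LL$ be the Galois closure of $K$, let $D$ be its degree, and let $w$ be the number of roots of unity in it. All constants in this section may depend on $K$, but not on $\gamma$. We write $h=h(\gamma)$, so that $h\gg1$ and $\log M\asymp h$.

The next lemma separates the primes into two kinds. Those of the first kind have small multiplicity. Those of the second kind behave like the prime divisors of a Lucas sequence.

\begin{lem}\label{lem:dich}
There is a constant $\kappa_1>0$ such that the following holds for all sufficiently large $n$. Let $p\nmid2n$ be a prime that is unramified in $\LL$, and embed $\LL$ in $\Qpbar$. Suppose that $x$ is a conjugate of $\gamma$, that $\zeta$ is a root of unity of order $n$, and that $v(x-\zeta)>0$. Then $p^D\equiv1\pmod n$, and at least one of the following holds:
\begin{enumerate}
\item[(i)] $v(x-\zeta)\log p\ll h\sqrt n$;
\item[(ii)] $n$ divides $w(p-1)$ or $w(p+1)$, and
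\[
v(x-\zeta)\log p\ll h\,p\exp\left(-\kappa_1\frac{\log p}{\log\log p}\right).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The reduction of $x$ has order $n$, and the residue degree of $p$ in $\LL$ divides $D$. Hence $p^D\equiv1\pmod n$. Let $\sigma$ be as in Section~\ref{sec:frob}, so that $v(\sigma x-\zeta^p)=v(x-\zeta)$.

Suppose first that $x$ and $\sigma x$ are multiplicatively independent. By the pigeonhole principle, there are integers $s,t$, not both zero, with $|s|,|t|\le\sqrt n$ and $s+tp\equiv0\pmod n$. Then $u=x^s(\sigma x)^t$ is not $1$, and $v(u-1)\ge v(x-\zeta)$. By \eqref{eq:liou},
\[
v(x-\zeta)\log p\le D\bigl(2h\sqrt n+\log2\bigr),
\]
which is (i).

Now suppose that $x^s=(\sigma x)^t$ for some $(s,t)\ne(0,0)$. Comparing heights shows that $s=\epsilon t$ with $\epsilon=\pm1$. So $\sigma x/x^\epsilon$ is a root of unity in $\LL$, and $y=x^w$ satisfies
\begin{equation}\label{eq:eigen}
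\sigma y=y^\epsilon.
\end{equation}
Reducing \eqref{eq:eigen}, we get $n\mid w(p-\epsilon)$. In particular $p$ is large. Let $m$ be the order of $\sigma$ in $\Gal(\LL/\Q)$. Since $y$ is not a root of unity, \eqref{eq:eigen} also gives $\epsilon^m=1$.

We construct auxiliary numbers satisfying the same relation as $y$. Put
\[
r=\left\lfloor\delta\,\frac{\log p}{\log\log p}\right\rfloor,
\]
where $0<\delta<1$ will be chosen in terms of $K$. Let $q_1<\dots<q_r$ be the first $r$ primes that split completely in $\LL$. By Chebotarev's theorem $q_r\ll r^2$, so that $q_r<p$. For each $i$, choose a prime ideal $\fq_i$ of $\LL$ above $q_i$, and a generator $\pi_i$ of $\fq_i^{H}$, where $H$ is the class number of $\LL$. After multiplying $\pi_i$ by a unit, we may assume that $h(\pi_i)\ll\log q_i$. Define
\[
\eta_i=\prod_{k=0}^{m-1}(\sigma^k\pi_i)^{\epsilon^k}.
\]
Then $\sigma\eta_i=\eta_i^\epsilon$ and $h(\eta_i)\ll\log r$.

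The ideals $\sigma^k\fq_i$ are distinct, so the $\eta_i$ are multiplicatively independent. Any relations among $y,\eta_1,\dots,\eta_r$ therefore span a space of dimension at most one, and each nontrivial relation involves some $\eta_i$. After omitting one suitable $\eta_i$, we obtain $r$ multiplicatively independent $p$-adic units $\alpha_1=y,\alpha_2,\dots,\alpha_r$, each with $\sigma\alpha_i=\alpha_i^\epsilon$.

Since $p$ is odd and unramified in $\LL$, we can write $\alpha_i=\xi_i\exp(\ell_i)$, where $\xi_i$ is the Teichm\"uller representative and $v(\ell_i)\ge1$. The relation $\sigma\alpha_i=\alpha_i^\epsilon$ gives $\xi_i^{p-\epsilon}=1$. Hence the $\xi_i$ generate a group of order $g\le p+1$, whatever the residue degree of $p$ may be. Moreover $\xi_1=\zeta^w$, so that
\[
v(x-\zeta)\le v(y-\zeta^w)=v(\ell_1).
\]
Proposition~\ref{prop:lfl}, with $b=(1,0,\dots,0)$ and $B=3$, now yields
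\[
v(x-\zeta)\log p\;\ll\;h(\log p)^2\left(c_0^r+p\left(\frac{C\,r\log r}{\log p}\right)^{r}\right),
\]
where $C\ge1$ depends only on $K$. We have $r\log r\le\delta\log p$. With $\delta=1/(eC)$, the expression in the large parentheses is at most $c_0^r+pe^{-r}$. This gives (ii), with $\kappa_1=\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $n$ be large in terms of $K$, and put
\[
\mathcal L=\frac{\log n}{\log\log n},\qquad\kappa=\frac{\kappa_1}{6},\qquad P=ne^{\kappa\mathcal L}.
\]
By Lemma~\ref{lem:prim},
\begin{equation}\label{eq:total}
\sum_{p\nmid n}\ord_p(R_n)\log p\gg\frac{hn}{\log\log n}.
\end{equation}
We bound the contribution of the primes $p\le P$ to this sum.

The prime $2$ and the primes that ramify in $\LL$ contribute $O(h)$, by Lemma~\ref{lem:frob}. For any other $p\nmid n$, formula \eqref{eq:local} expresses $\ord_p(R_n)$ as a sum of at most $D$ terms $v(x-\zeta)$, each of the kind considered in Lemma~\ref{lem:dich}.

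The congruence $p^D\equiv1\pmod n$ confines $p$ to at most $2D^{\omega(n)}$ residue classes. The terms of type (i) thus contribute
\[
\ll D^{\omega(n)}\cdot\frac Pn\cdot h\sqrt n\ll hn^{3/4}.
\]
Terms of type (ii) occur for only $O(P/n)$ primes $p\le P$, all of which satisfy $p\ge n/w-1$. They contribute
\[
\ll\frac Pn\cdot hPe^{-\kappa_1\mathcal L/2}=hn\,e^{-\kappa\mathcal L}.
\]
For large $n$, these three contributions together are smaller than the lower bound in \eqref{eq:total}. Hence $R_n$ has a prime factor $p>P$. As $p>n$, Lemma~\ref{lem:local} gives a primitive divisor above $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\gamma$ be a root of $F$ that is neither zero nor a root of unity. Its minimal polynomial $f$ divides $F$ in $\Z[X]$, so $R_n$ divides $\Res(F,X^n-1)$. The proof above produces a sufficiently large prime factor of $R_n$.

If $F$ is the characteristic polynomial of Frobenius on $A$, then $\#A(\F_{q^n})=|\Res(F,X^n-1)|$. The roots of $F$ have absolute value $\sqrt q$, so the first assertion applies.
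\end{proof}

\section{Concluding remarks}

We do not know the best exponent of $d$ in Theorem~\ref{thm1}; it lies between $1$ and $3$. The exponent $3$ arises twice in the proof. At the Archimedean places, Theorem~\ref{thm:mat} costs a factor $d^2$ for each of the $d$ conjugates. At the finite places, Lemma~\ref{lem:frob} costs a factor $d^3$ when $n$ has a prime factor slightly less than $d$. A smaller exponent would require improving both estimates.

In Theorem~\ref{thm2}, the constants depend on the field through the heights of the auxiliary numbers $\eta_i$, and through the ramified primes. We have not been able to make them depend on the degree alone.

\end{document}
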